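# Time change rigidity for products of horocycle flows in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study products of two or more horocycle flows of closed oriented surfaces of variable negative curvature, in the Margulis parametrization. We prove that every Kakutani equivalence between such products is induced by isometries of the surfaces, up to a displacement along orbits and the obvious symmetries. The time change is only assumed to be integrable. In particular, the Kakutani class of the Cartesian square of a horocycle flow determines the surface up to homothety, although the horocycle flows themselves are all Kakutani equivalent. For constant curvature this is a theorem of Lindenstrauss and Wei.

## 1. Introduction

### 1.1. Kakutani equivalence of horocycle flows

The classification of flows up to time change goes back to Kakutani [Kak], and was developed in the 1970s by Feldman, Katok, Ornstein, Rudolph and Weiss, see [Ka1, ORW]. Let $(X,m,T)$ and $(X',m',T')$ be ergodic probability preserving flows. A *Kakutani equivalence* is a bimeasurable bijection $\Phi$ between invariant sets of full measure such that, for some positive $\alpha\in L^1(m)$,

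$$
\Phi(T_sz)=T'_{\tau(z,s)}\Phi(z),\qquad \tau(z,s)=\int_0^s\alpha(T_rz)\,dr,\qquad \Phi_*(\alpha m)=\Big(\int\alpha\,dm\Big)m'. \tag{1.1}
$$

Its inverse is again a Kakutani equivalence, with the function $1/(\alpha\circ\Phi^{-1})$. This equivalence relation is not Borel [GK], so one can hope for a classification only within specific families of flows.

In this paper a *surface* $S$ is closed, connected and oriented. It carries a smooth metric of negative curvature, scaled so that the geodesic flow $g_t$ on $M=T^1S$ has topological entropy one. Let $\mu$ be the measure of maximal entropy. By the work of Margulis and Marcus [Mg, Ma1, Ma2], the oriented strong unstable leaves are the orbits of a continuous flow $h_s$ satisfying

$$
g_t\circ h_s=h_{e^ts}\circ g_t . \tag{1.2}
$$

This *horocycle flow* is minimal, preserves $\mu$ and is mixing. It is unique up to a constant factor in $s$. We fix this factor by requiring that the projection of $h_{[0,1]}x$ to $S$ has $\mu$-average length one.

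The isomorphism problem for these flows was solved by Ratner [Ra4] in constant curvature. In general, Feldman and Ornstein proved that an isomorphism is, up to some $h_v$, a $C^1$ conjugacy of the geodesic flows. By the theorems of Croke and Otal, such a conjugacy is the derivative of an isometry followed by a time shift. With our normalization this gives the following.

**Theorem 1.1** ([FO, Cr, Ot1])**.** *Every measure isomorphism between the horocycle flows of two surfaces $S$ and $S'$ is a.e. equal to $h_v\circ d\iota$, for some $v\in\mathbb R$ and some orientation preserving isometry $\iota:S\to S'$.*

If time changes are allowed, all information about $S$ is lost. Every horocycle flow is *standard*, that is, Kakutani equivalent to an irrational linear flow on $\mathbb T^2$, see [Ra1, KVW2].

Products behave differently. In constant curvature, Ratner proved that $h\times h$ is not standard [Ra2] and that different Cartesian powers are inequivalent [Ra3]. Her invariant was computed for all unipotent flows on compact quotients of semisimple groups in [KVW1], and it does not depend on the lattice. She asked in [Ra6] whether the lattice can nevertheless be detected. Lindenstrauss and Wei [LW] answered this by showing that Kakutani equivalent non-standard unipotent flows on quotients of semisimple groups are algebraically isomorphic. We refer to [NW, KKVW] for subsequent work, also on homogeneous spaces. Related results for non-algebraic flows include the non-standardness of certain products [KW] and disjointness theorems [DKW].

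To our knowledge, Ratner's question has remained open in variable curvature. The proof in [LW] does not apply there, since it rests on the polynomial divergence of unipotent orbits and on an ergodic theorem for an ambient $\mathrm{SL}_2(\mathbb R)$-action. Our main result settles this case.

Given surfaces $S_1,\dots,S_k$, let $Z=M_1\times\dots\times M_k$, and denote the product measure again by $\mu$. For $v\in\mathbb R^k$ and $\mathbf 1=(1,\dots,1)$, set

$$
h_v=h_{v_1}\times\dots\times h_{v_k},\qquad H_s=h_{s\mathbf 1},\qquad G_t=g_t\times\dots\times g_t .
$$

Let $(Z',\mu')$ be built in the same way from $S_1',\dots,S_l'$. We use the same letters for the flows on $Z'$.

**Theorem 1.2.** *Let $k\geq2$ and $l\geq 1$, and let $\Phi$ be a Kakutani equivalence from $(Z,\mu,H)$ to $(Z',\mu',H)$. Then $k=l$. After reordering the factors, there are orientation preserving isometries $\iota_i:S_i\to S_i'$, constants $t\in\mathbb R$ and $v\in\mathbb R^k$, and a measurable function $f:Z\to\mathbb R$ such that*

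$$
\Phi(z)=H_{f(z)}\,h_v\,G_t\big(d\iota_1(z_1),\dots,d\iota_k(z_k)\big)\qquad\text{for $\mu$-a.e. } z.
$$

*In particular, $\tau(z,s)=e^ts+f(H_sz)-f(z)$.*

Isometries induce isomorphisms, so Theorem 1.2 classifies these products completely. For squares it reads as follows.

**Corollary 1.3.** *The Cartesian squares of the horocycle flows of $S$ and $S'$ are Kakutani equivalent if and only if there is an orientation preserving isometry from $S$ to $S'$.*

### 1.2. Matchings and renormalization

We now outline the proof. Its overall plan is that of [LW]. One shows that $\Phi$ preserves pairs of orbits which stay close for a long time, deduces that it commutes with $G_t$ up to a displacement along orbits, and passes to the limit in $G_{-t}\Phi G_t$. The last step originates in Ratner's work on Hölder time changes [Ra5]. The first and the last step need new arguments here.

If two orbits stay close, then their images under $\Phi$ are close at a set of times of positive density. A priori, this closeness may be realized by many different lifts to the universal cover. Theorem 2.3 shows that one lift dominates. As in [Ra2, KVW1, LW], the reason is that a long encounter with one lift excludes long encounters with other lifts for an even longer time. We turn this into a bound at all scales by doubling the scale at a summable relative loss. This type of induction is also used for lower bounds on passage times in dependent first passage percolation, see [AP, Section 2].

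In variable curvature, the shear between two nearby horocycles is governed by the Liouville current rather than by a polynomial. The shears in two factors could in principle cancel. We use Katok's entropy rigidity theorem [Ka2] to show that they can cancel only on a porous set of times.

For the last step, write $G_{-t}\Phi(G_tz)=H_{f_t(z)}\Phi(z)$. No integrability of $f_t$ is known in advance. We show that the set on which $|f_t|$ is very large corresponds to a set which is thin along the geodesic flow of a single factor. This gives a polynomial tail bound, Lemma 3.4, which replaces the $\mathrm{SL}_2(\mathbb R)$ ergodic theorem of [LW].

Section 2 contains the matching theorem, Section 3 the proof of Theorem 1.2, and Section 4 some examples. We treat constant curvature as well, since only one of the two products might have constant curvature. Lebesgue measure on $\mathbb R$ is written $|\cdot|$. The constants $c,C$ may change from line to line, while numbered constants are fixed.

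## 2. Matchings of horocycle orbits

### 2.1. Setup and results

We begin with a single surface $S=\Gamma\backslash\tilde S$. We equip $M$ and $\tilde M=T^1\tilde S$ with the Sasaki distance $d$, and write $x^\pm\in\partial\tilde S$ for the endpoints of the geodesic through $x\in\tilde M$. Lengths of stable and unstable arcs are measured in $\tilde S$.

Let $\varphi(x)$ be the geodesic curvature of the unstable horocycle at $x$. This is the rate at which $g_t$ expands unstable lengths. It is Hölder continuous and takes values in an interval $[\varphi_-,\varphi_+]\subset(0,\infty)$. Stable lengths are contracted at rates in the same interval.

Fix $x,y\in\tilde M$. There is at most one $s$ with $(h_sx)^+=y^-$, and we call it the *pole*. For all other $s$, define $\sigma(s)$ and $a(s)$ by

$$
h_{\sigma(s)}y\in W^{ss}\big(g_{a(s)}h_sx\big),
$$

where $W^{ss}$ denotes the strong stable leaf. The map $\sigma$ extends to an orientation preserving homeomorphism of $\mathbb R\cup\{\infty\}$ which sends the pole to $\infty$. Hence

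$$
\sigma(r)<\sigma(s)\quad\text{if $s<r$ and the pole lies between $s$ and $r$.} \tag{2.1}
$$

We use two classical facts. The first is the holonomy property of the Margulis measures [Mg]: away from the pole, $\sigma$ is $C^1$ and

$$
\sigma'(s)=e^{a(s)}. \tag{2.2}
$$

The second is Stokes' formula for the contact form, see [Ot2]: for a pole-free interval $I=[s_1,s_2]$,

$$
\nu(I):=|a(s_2)-a(s_1)|=\mathcal L\big([x^-,y^-]\times (h_Ix)^+\big). \tag{2.3}
$$

Here $\mathcal L$ is the Liouville current, that is, the symplectic area on the space of geodesics, and $[x^-,y^-]$ is the arc disjoint from $(h_Ix)^+$. In particular, on pole-free intervals $a$ is monotone and $\nu$ is a measure. It vanishes if and only if $x^-=y^-$.

By (1.2), replacing $(x,y)$ by $(g_{-t}x,g_{-t}y)$ replaces $\sigma(s)$ by $e^{-t}\sigma(e^ts)$ and $a(s)$ by $a(e^ts)$.

**Lemma 2.1.** *There exist $\varepsilon_0\in(0,1/10)$ and $C_0\geq1$ with the following property. Let $I$ be a compact pole-free interval with $|I|=e^t$ and $\nu(I)\le\varepsilon_0$, and let $s\in I$.*

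*(i) For every interval $J$ with $s\in J\subset I$ and $|J|=e^r$,*

$$
C_0^{-1}\nu(I)\le\nu(J)\exp\Big(\int_r^t\varphi(g_{-q}h_sx)\,dq\Big)\le C_0\,\nu(I).
$$

*(ii) The stable arc from $g_{-t}h_sx$ to $g_{-t-a(s)}h_{\sigma(s)}y$ has length at most $C_0\nu(I)$.*

*Proof.* After translating and rescaling, we may assume that $s=t=0$. To a point of $W^{ss}(x)$ and a point of $h_{[-1,1]}x$, associate the geodesic from the backward endpoint of the first to the forward endpoint of the second. Use arc length on both leaves, and restrict the first point to distance at most $\rho_0$ from $x$.

The horocycle foliations are $C^1$ by [HP]. So for small $\rho_0$ we obtain a $C^1$ chart of the space of geodesics, which depends continuously on $x$. By cocompactness, the density of $\mathcal L$ in this chart is bounded above and below, uniformly in $x$.

Let $\rho$ be the length in (ii). If $\rho>\rho_0$, then (2.3) gives $\nu(I)\geq c\rho_0$, which is excluded for small $\varepsilon_0$. Hence $\nu(J)$ is comparable to $\rho$ times the length of $h_Jx$. Taking $J=I$ gives (ii). The arc $g_{-r}h_Jx$ has length comparable to one. By bounded distortion, the length of $h_Jx$ is therefore comparable to $\exp(-\int_r^0\varphi(g_{-q}x)\,dq)$, which gives (i). ∎

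In particular, under the assumptions of the lemma,

$$
C_0^{-1}\big(|J|/|I|\big)^{\varphi_+}\nu(I)\le\nu(J)\le C_0\big(|J|/|I|\big)^{\varphi_-}\nu(I). \tag{2.4}
$$

**Lemma 2.2.** *(i) For every $\varepsilon>0$ there is $\eta>0$ such that, if $d(h_sx,h_{s'}y)<\eta$, then $s$ is not the pole, $|a(s)|<\varepsilon$ and $|\sigma(s)-s'|<\varepsilon$.*

*(ii) For every $\eta>0$ there is $\varepsilon>0$ such that $d(h_sx,h_{s'}y)<\eta$ whenever $|\sigma(s)-s'|<\varepsilon$ and $s$ lies in a compact pole-free interval of length at least one on which $|a|<\varepsilon$.*

*Proof.* The numbers $\sigma(0)$ and $a(0)$ depend continuously on $(x,y)$ near the diagonal and vanish on it. Together with cocompactness this gives (i). For (ii), join $h_sx$ to $h_{s'}y$ by a stable arc, a $g$-orbit segment of duration $|a(s)|$, and an $h$-orbit segment of duration $|\sigma(s)-s'|$. The stable arc has length at most $2C_0\varepsilon$ by Lemma 2.1(ii), because $g_t$ shortens stable arcs for $t\geq0$. ∎

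For the rest of this section, $Z$ is a product of $k\geq2$ factors. We set $\tilde Z=\prod\tilde M_i$ and $\Gamma=\prod\Gamma_i$, and use the maximum of the distances. We choose $\varphi_\pm,\varepsilon_0,C_0$ to work for all factors, and we identify subsets of $Z$ with their preimages in $\tilde Z$. We say that $Z$ has *constant curvature* if every $S_i$ does, and *variable curvature* otherwise.

A pair $x,y\in\tilde Z$ has data $\sigma_i,a_i,\nu_i$ and at most $k$ poles. Fix $\eta_0>0$ such that Lemma 2.2(i) holds with $\varepsilon=\varepsilon_0/2$, and such that $d(x,\gamma x)>2\eta_0$ for all $x\in\tilde Z$ and $\gamma\neq1$. We call $s'$ a *partner* of $s$ if $d(H_sx,H_{s'}y)<\eta_0$. Define

$$
A=A(x,y)=\{s\in\mathbb R: s\text{ has a partner}\},\qquad A_K=\{s\in A:H_sx\in K\}\quad(K\subset Z).
$$

Then $|\sigma_i-\sigma_j|\le1$ on $A$. A compact interval is *admissible* for $(x,y)$ if it contains no pole and both its endpoints lie in $A$. On an admissible interval $I$, monotonicity gives $|a_i|\le\varepsilon_0/2$. Thus $\nu_i(I)\le\varepsilon_0$, and Lemma 2.1 applies to $I$ and to its subintervals.

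A Borel set $K\subset Z$ is *regular* if, for every $F\in C(Z)$ and every integer $b\geq2$,

$$
\frac1N\sum_{n=1}^NF(G_{-n\log b}z)\longrightarrow\int F\,d\mu\qquad\text{uniformly in }z\in K.
$$

In constant curvature we also require that $G_{-n}K\cap B_n=\varnothing$ for all large $n$. Here $(B_n)$ is a sequence of sets with $\sum\mu(B_n)<\infty$, defined in Section 2.4.

Since $G$ is mixing, the theorems of Birkhoff and Egorov and the Borel–Cantelli lemma give regular sets of measure arbitrarily close to one. Recall that $\mu$ has full support. If $K$ is regular, $U\neq\varnothing$ is open and $0<p<q$, then for all large $N$ and all $z\in K$,

$$
\#\big\{n\in[pN,qN]\cap\mathbb N:G_{-n\log b}z\in U\big\}\geq\tfrac12\mu(U)(q-p)N>0. \tag{2.5}
$$

We can now state the main result of this section.

**Theorem 2.3.** *Let $K$ be regular, $D\geq1$ and $\delta>0$. There exists $\eta\in(0,\eta_0]$ with the following property. Let $x,y\in\tilde Z$ and $N>0$. Let $E\subset[0,N]$ be a Borel set containing $0$, and let $\pi:E\to\mathbb R$ and $\gamma:E\to\Gamma$ be Borel maps with $\gamma(0)=1$. Suppose that*

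- *(a) $H_sx\in K$ and $d\big(H_sx,\gamma(s)H_{\pi(s)}y\big)<\eta$ for all $s\in E$;*
- *(b) $|\pi(s)-\pi(r)|\le D(1+|s-r|)$ for all $s,r\in E$;*
- *(c) $|E\cap[0,r]|\geq\delta r$ for all $r\in[0,N]$.*

*Then $|\{s\in E\cap[0,r]:\gamma(s)=1\}|\geq\delta r/2$ for all $r\in[0,N]$.*

### 2.2. Renormalization

For $\kappa\in(0,1/4]$, an admissible interval $I$ is called a *$\kappa$-block* if

$$
\sup_I|a_i-a_j|\le|I|^{\kappa-1}\qquad\text{for all }i,j,
$$

and if, in variable curvature, also $\nu_i(I)\le|I|^{\kappa-1}$ for all $i$. A *block* is a $\frac14$-block. The proof of Theorem 2.3 rests on two lemmas. The first produces blocks, and the second separates blocks which belong to different lifts.

**Lemma 2.4.** *For every $\kappa\in(0,1/4]$ there is $\theta(\kappa)>0$ such that the following holds for each regular $K$ and all large $L$. If $x,y\in\tilde Z$, and $I$ is an admissible interval of length $L$ with $|A_K\cap I|\geq L^{1-\theta(\kappa)}$, then $I$ is a $\kappa$-block.*

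**Lemma 2.5.** *There is $\theta_0\in(0,1/100]$ such that the following holds for each regular $K$ and all large $L$. Let $x,y\in\tilde Z$ and $\gamma\in\Gamma$. Suppose that $(x,y)$ and $(x,\gamma y)$ have blocks with lengths in $[L^{1-\theta_0},L]$. Let $s$ and $r$ be their respective left endpoints, with partners $s'$ and $r'$. If*

$$
H_sx\in K,\qquad |s-r|\le L,\qquad|s'-r'|\le L,
$$

*then $\gamma=1$.*

We first deduce the theorem from these lemmas.

*Proof of Theorem 2.3.* Set $\theta=\frac13\min\{\theta_0,\theta(1/4)\}$ and $E_\gamma=\{s\in E:\gamma(s)=\gamma\}$. We claim that there is $L_0=L_0(K,D)$ such that, for every interval $W$ of length $L\geq L_0$,

$$
|E_\gamma\cap W|\geq L^{1-\theta}\quad\text{for at most one }\gamma\in\Gamma. \tag{2.6}
$$

Indeed, let $\gamma$ satisfy this inequality. The poles of $(x,\gamma y)$ cut $W$ into at most $k+1$ pieces. So there is an admissible interval $I\subset W$ for this pair, with endpoints in $E_\gamma$, such that $|E_\gamma\cap I|\geq L^{1-2\theta}$. By Lemma 2.4 it is a block. By (b), the set $\pi(E\cap W)$ has diameter at most $2DL$. Lemma 2.5 at scale $2DL$ now gives (2.6).

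We enlarge $L_0$ so that $L_0^{-\theta}/(1-2^{-\theta})\le\delta/10$. We then choose $\eta$ so small that

$$
\gamma(s)=\gamma(r)\quad\text{whenever }s,r\in E\text{ and }|s-r|\le L_0. \tag{2.7}
$$

This is possible. Otherwise, (b) and cocompactness would give, in the limit $\eta\to0$, a point $x\in\tilde Z$, numbers $u,u'$ and $\gamma\neq1$ with $H_ux=\gamma H_{u'}x$. This cannot happen, since each $\Gamma_i$ acts freely and horocycle flows have no periodic orbits.

Define the defect of an interval $W$ by

$$
\Delta(W)=|E\cap W|-\max_\gamma|E_\gamma\cap W|.
$$

By (2.7), $\Delta(W)=0$ if $|W|\le L_0$. Suppose $|W|>L_0$, and let $W_1,W_2$ be the halves of $W$. Either the maximizing elements for $W_1$ and $W_2$ coincide, or by (2.6) one of the two maxima is less than $|W|^{1-\theta}$. In both cases,

$$
\Delta(W)\le\Delta(W_1)+\Delta(W_2)+|W|^{1-\theta}.
$$

Iterating this inequality, we obtain for every interval $W$

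$$
\Delta(W)\le|W|\sum_{n\geq0}(2^nL_0)^{-\theta}\le\frac{\delta}{10}|W|.
$$

Let $\gamma_r$ be a maximizing element for $[0,r]$, where $0<r\le N$. By (c), it has mass at least $9\delta r/10$ in $[0,r]$, while all other elements together have mass at most $\delta r/10$. Since $\gamma_{r/2}$ has mass at least $9\delta r/20$ there, we get $\gamma_r=\gamma_{r/2}$. Halving repeatedly and using (2.7), we conclude that $\gamma_r=\gamma(0)=1$. ∎

### 2.3. Proof of Lemmas 2.4 and 2.5 in variable curvature

In this subsection we assume, without loss of generality, that $S_1$ does not have constant curvature. The idea for Lemma 2.4 is that $\sigma_1-\sigma_j$ can stay bounded only where $\nu_1$ and $\nu_j$ nearly cancel. By Lemma 2.1(i), their ratio changes from one scale to another by a Birkhoff integral of $\varphi_1-\varphi_j$, and these integrals are unbounded.

*Proof of Lemma 2.4.* Fix $j\neq1$ and write $\bar\nu=\nu_1+\nu_j$. It suffices to prove, for each such $j$, that

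$$
\bar\nu(I)\le L^{\kappa/2-1}. \tag{2.8}
$$

Indeed, the endpoints of $I$ lie in $A$. By (2.2) and the mean value theorem, for any $i,i'$ there is a point of $I$ at which $|a_i-a_{i'}|\le4/L$. Then (2.8) gives $\sup_I|a_i-a_{i'}|\le4/L+2L^{\kappa/2-1}\le L^{\kappa-1}$.

Suppose that (2.8) fails, and set $\beta=\kappa/(4+4\varphi_+)$. By (2.4),

$$
|J|\,\bar\nu(J)\geq C_0^{-1}L^{\kappa/4}\qquad\text{for all intervals }J\subset I\text{ with }|J|\geq L^{1-\beta}. \tag{2.9}
$$

Let $c_1=C_0^{-1}7^{-\varphi_+}$ and $\Lambda=2/c_1$. Call $J$ *unbalanced* if one of $\nu_1(J)$, $\nu_j(J)$ exceeds $\Lambda$ times the other.

*Step 1: unbalanced intervals contain gaps.* Let $J$ be unbalanced and as in (2.9). Cut it into seven equal parts. We claim that one of them is disjoint from $A$.

Otherwise, pick points of $A$ in the first, third, fifth and seventh part. Apply the mean value theorem to $\sigma_1-\sigma_j$ between the first two points, and between the last two. We obtain an interval $J'\subset J$, containing the fourth part, at whose endpoints $|a_1-a_j|\le28/|J|$. Hence

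$$
|\nu_1(J')-\nu_j(J')|\le56/|J|.
$$

On the other hand, (2.4) gives $c_1\nu_i(J)\le\nu_i(J')\le\nu_i(J)$ for all $i$. Since $J$ is unbalanced, the left-hand side above is at least $c_1\bar\nu(J)/4$. This contradicts (2.9) for large $L$.

*Step 2: a source of unbalanced intervals.* For $T>0$, consider the open set

$$
U=\Big\{z\in Z:\Big|\int_0^T\big(\varphi_1(g_qz_1)-\varphi_j(g_qz_j)\big)\,dq\Big|>2\log(\Lambda C_0)\Big\}.
$$

It is non-empty for some $T$. Otherwise, the Birkhoff integrals of $\varphi_1$ at any two points would differ by a bounded amount. So $\varphi_1$ would have the same integral for the Liouville measure as for $\mu_1$. By Pesin's formula and Ruelle's inequality, the Liouville measure would then have maximal entropy. By Katok's theorem [Ka2], this happens only in constant curvature.

Fix such a $T$, and an integer $b\geq14e^T$. Let $Q\subset I$ be a $b$-adic interval of length $b^n\geq L^{1-\beta/2}$. Suppose that $Q$ contains a point $s$ with $G_{-n\log b}H_sx\in U$. Choose an interval $J$ with $s\in J\subset Q$ and $|J|=e^{-T}|Q|$. By Lemma 2.1(i) and the definition of $U$, at least one of $Q$ and $J$ is unbalanced. By Step 1, $Q$ contains an interval of length $2|Q|/b$ which is disjoint from $A$. So one of the $b$ children of $Q$ is disjoint from $A$.

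*Step 3: counting.* We finish with the usual estimate for mean porous sets, cf. [KR]. Let $Q_0\subset I$ be a $b$-adic interval which meets $A$, and whose length is the largest power of $b$ not exceeding $L^{1-\beta/4}$. By Step 2 and (2.5), every $s\in A_K\cap Q_0$ lies in at least

$$
p:=\frac{\mu(U)\beta\log L}{8\log b}
$$

$b$-adic subintervals of $Q_0$, of length at least $b$, which have a child disjoint from $A$.

Give $Q_0$ mass one, and recursively split the mass of each interval equally among those children which meet $A$. Every unit interval meeting $A_K$ receives mass at least $(1-1/b)^{-p}/|Q_0|$. Hence $|A_K\cap Q_0|\le(1-1/b)^p|Q_0|$. Summing over $Q_0$ and adding the two ends of $I$, we get

$$
|A_K\cap I|\le(1-1/b)^pL+2L^{1-\beta/4}.
$$

For large $L$ this is less than $L^{1-\theta(\kappa)}$, where $\theta(\kappa)>0$ depends only on $\kappa$ and the surfaces. This contradiction proves (2.8). ∎

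*Proof of Lemma 2.5.* Let $I$ be the block of $(x,y)$. By Lemma 2.1(ii), for $q\geq\log|I|$ the stable arc from $g_{-q}h_sx_i$ to $g_{-q-a_i(s)}h_{\sigma_i(s)}y_i$ has length at most

$$
C_0|I|^{-3/4}e^{\varphi_+(q-\log|I|)}.
$$

Set $c_2=1/(2\varphi_+)$, and choose $\theta_0$ so small that $(1-\theta_0)(1+3c_2/2)\geq1+c_2$. Then for $\log L\le q\le(1+c_2)\log L$ this length is at most $C_0$, and therefore

$$
d(G_{-q}H_sx,G_{-q}H_{s'}y)\le C .
$$

In the same way, $d(G_{-q}H_rx,\gamma G_{-q}H_{r'}y)\le C$. For these $q$ we also have $e^{-q}|s-r|\le1$ and $e^{-q}|s'-r'|\le1$. By (1.2) and the triangle inequality, there is a constant $C_1$, depending only on the surfaces, such that

$$
d(G_{-q}H_sx,\gamma G_{-q}H_sx)\le C_1\qquad\text{for }\log L\le q\le(1+c_2)\log L. \tag{2.10}
$$

Let $V_T\subset Z$ be the set of points with a lift $w$ such that, for some $\gamma'\neq1$, one has $d(G_qw,\gamma'G_qw)\le C_1$ for all $|q|\le T$. For $w$ in a compact set there are only finitely many candidates for $\gamma'$. Hence $V_T$ is closed, and a point lying in all the $V_T$ has a coordinate on a closed geodesic. So we can fix $T$ such that the open set $Z\setminus V_T$ is non-empty.

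If $\gamma\neq1$, then (2.10) shows that $G_{-q}H_sx\in V_T$ for all $q$ between $\log L+T$ and $(1+c_2)\log L-T$. Since $H_sx\in K$, this contradicts (2.5) for large $L$. ∎

### 2.4. Proof of Lemmas 2.4 and 2.5 in constant curvature

Here we use polynomial divergence and a Borel–Cantelli argument, as in [KVW1, LW]. We identify $\tilde M_i$ with $\mathrm{PSL}_2(\mathbb R)$, on which $\Gamma_i$ acts on the left, and work with representatives in $\mathrm{SL}_2(\mathbb R)$. The flows are

$$
g_tx=x\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad h_sx=x\begin{pmatrix}1&0\\s&1\end{pmatrix}.
$$

Then $1/\sigma_i(s)$ is the image of $1/s$ under the Möbius map $y_i^{-1}x_i$. In particular, $\sigma_i$ is a Möbius map, and on pole-free intervals its denominator can be taken to be the affine function $\ell_i=e^{-a_i/2}$.

*Proof of Lemma 2.4.* The function $P=\ell_i\ell_j(\sigma_i-\sigma_j)$ is a polynomial of degree at most two, and $|P|\le4$ on $A\cap I$. Set $\theta=\theta(\kappa)=\kappa/3$. The set $A\cap I$ contains three points at mutual distances at least $L^{1-\theta}/4$. Lagrange interpolation gives $|P|\le CL^{2\theta}$ and $|P'|\le CL^{2\theta-1}$ on $I$. On $I$ we also have $1/2\le\ell_i\le2$ and $|\ell_i'|\le2/L$. Hence $|\sigma_i'-\sigma_j'|\le CL^{2\theta-1}$, and the claim follows from (2.2). ∎

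We now define $B_n$. It is the set of points with a lift $w$ for which there are non-trivial $\gamma_1\in\Gamma_1$ and $\gamma_2\in\Gamma_2$ such that, for some choice of representatives, the matrices $W_i=w_i^{-1}\gamma_iw_i$ satisfy

$$
\|W_1\|,\|W_2\|\le e^{n/30},\qquad\|W_1-W_2\|\le e^{-n/3}.
$$

To estimate $\mu(B_n)$, take $w$ in a bounded fundamental domain. There are at most $Ce^{4n/30}$ possible pairs $(\gamma_1,\gamma_2)$. Fix one of them, and fix $w_2$. The lower left entry of $W_1$ equals $\det(e,\gamma_1e)$, where $e$ is the first column of $w_1$. This is a quadratic form in $e$ with discriminant $(\operatorname{tr}\gamma_1)^2-4\geq c$. So its second derivative in some unit direction is at least $c$ in absolute value.

The law of $e$ has bounded density and bounded support. The probability that this entry lies within $e^{-n/3}$ of a given number is therefore at most $Ce^{-n/6}$. It follows that $\mu(B_n)\le Ce^{-n/30}$, which is summable.

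*Proof of Lemma 2.5.* Take $\theta_0=1/100$, and let $[s,s+\lambda]$ be the block of $(x,y)$. The Möbius maps of the pair $(G_{-\log\lambda}H_sx,\,G_{-\log\lambda}H_{s'}y)$ are

$$
u\longmapsto\frac{\sigma_i(s)-s'}{\lambda}+\frac{u}{\ell_i(s)\big((1-u)\ell_i(s)+u\,\ell_i(s+\lambda)\big)} .
$$

By the definition of a block, their matrices are bounded and differ from each other by at most $C\lambda^{-3/4}$.

Let $n=\lceil\log L\rceil$, $w=G_{-n}H_sx$ and $w'=G_{-n}H_{s'}y$. Passing from time $\log\lambda$ to time $n$ multiplies matrix entries by at most $eL^{\theta_0}$. Hence $w_i'=w_iP_i$, where

$$
\|P_i\|\le CL^{\theta_0},\qquad\|P_i-P_j\|\le CL^{-1/2}.
$$

In the same way, the second block gives $\gamma_iw_i'N'=w_iNQ_i$. Here the $Q_i$ satisfy the same bounds as the $P_i$. The matrices $N$ and $N'$ are the unipotent matrices with parameters $e^{-n}(r-s)$ and $e^{-n}(r'-s')$, so they are bounded and do not depend on $i$. Thus the matrices

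$$
W_i=w_i^{-1}\gamma_iw_i=NQ_iN'^{-1}P_i^{-1}
$$

satisfy $\|W_i\|\le CL^{2\theta_0}\le e^{n/30}$ and $\|W_i-W_j\|\le CL^{\theta_0-1/2}\le e^{-n/3}$.

Since $H_sx\in K$, we have $w\notin B_n$ for large $L$. So $\gamma_1$ or $\gamma_2$ is trivial. Then every $W_i$ is within $e^{-n/3}$ of $\pm1$. By discreteness and cocompactness, $\gamma=1$. ∎

## 3. Applications to Kakutani equivalences

### 3.1. Preservation of shadowing

Let $T$ be a continuous flow on a compact metric space. We say that $z'$ *$(\eta,L)$-shadows* $z$ if there is a $C^1$ map $\chi:[0,L]\to\mathbb R$ with

$$
\chi(0)=0,\qquad\tfrac12\le\chi'\le2,\qquad d(T_sz,T_{\chi(s)}z')<\eta\quad\text{for all }s\in[0,L].
$$

On a product of unit tangent bundles, shadowing always refers to the flow $H$.

**Lemma 3.1.** *For every $\eta'>0$ there is $\eta>0$ with the following property. If $z'\in Z$ $(\eta,L)$-shadows $z\in Z$ and $0\le t\le\log L$, then $G_{-t}z'$ $(\eta',e^{-t}L)$-shadows $G_{-t}z$.*

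*Proof.* Choose lifts $x,y$ with $d(x,y)<\eta\le\eta_0$. By continuity, $d(H_sx,H_{\chi(s)}y)<\eta$ on $[0,L]$. By Lemma 2.2(i), this interval is pole-free, and $|a_i|$ and $|\sigma_i-\chi|$ are uniformly small on it. These bounds persist for $(G_{-t}x,G_{-t}y)$ on $[0,e^{-t}L]$, with the map $s\mapsto e^{-t}\chi(e^ts)$. Now apply Lemma 2.2(ii). ∎

The next proposition plays the role of the main lemma of [LW].

**Proposition 3.2.** *Let $T$ be a continuous flow on a compact metric space $X$, with an ergodic invariant probability measure $m$. Let $\Phi$ be a Kakutani equivalence from $(X,m,T)$ to a product $(Z,\mu,H)$ with at least two factors. Then there are sets $Y\subset X$, of measure arbitrarily close to one, such that $\Phi(Y)$ is contained in a regular set and the following holds. For all $\kappa\in(0,1/4]$ and $\eta'\in(0,\eta_0]$ there are $\eta>0$ and $L_1<\infty$ such that, for all $z,z'\in Y$:*

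*(i) If $z'$ $(\eta,L)$-shadows $z$ and $L\geq L_1$, then $\Phi(z')$ $(\eta',L^{1-\kappa})$-shadows $\Phi(z)$. Moreover, if $x,y$ are lifts of $\Phi(z),\Phi(z')$ with $d(x,y)<\eta'$, then $[0,\rho]$ is a block of $(x,y)$ for some $\rho\in[L^{1-\kappa},L]$.*

*(ii) If $|t|\le\log2$ and $d(T_sz,T_{e^ts}z')<\eta$ for all $s\geq0$, then $\Phi(z')=h_vG_t\Phi(z)$ for some $v\in\mathbb R^k$.*

*Proof.* Let $\varepsilon>0$. By Lusin's theorem and the pointwise and maximal ergodic theorems, there are a compact set $Y_1$ with $m(Y_1)>1-\varepsilon$, a regular set $K\supset\Phi(Y_1)$ and $D_1\geq1$ with the following properties. The map $\Phi$ is continuous on $Y_1$. For $z\in Y_1$ we have $\tau(z,s)/s\to\int\alpha\,dm$ as $s\to\infty$, and

$$
\alpha(z)\geq D_1^{-1},\qquad D_1^{-1}|s|-D_1\le|\tau(z,s)|\le D_1|s|\quad\text{for all }s\in\mathbb R. \tag{3.1}
$$

Let $Y$ be the set of $z\in Y_1$ such that $|\{s\in[0,r]:T_sz\notin Y_1\}|\le r/10$ for all $r>0$. By the maximal inequality, $m(Y)\geq1-11\varepsilon$.

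*Step 1: construction of a matching.* Let $z,z'\in Y$, and suppose that $z'$ $(\eta,L)$-shadows $z$ with the map $\chi$. Set

$$
F=\{s\in[0,L]:T_sz\in Y_1,\ T_{\chi(s)}z'\in Y_1\}.
$$

Then $0\in F$, and $|F\cap[0,r]|\geq r-r/10-2r/5=r/2$ for all $r\le L$. Define

$$
N=\tau(z,L),\qquad E=\tau(z,F),\qquad\pi(\tau(z,s))=\tau(z',\chi(s)).
$$

By (3.1) and the cocycle identity, $N\geq L/(2D_1)$, and conditions (b) and (c) of Theorem 2.3 hold with $D=3D_1^3$ and $\delta=1/(2D_1^2)$.

Since $\Phi$ is uniformly continuous on $Y_1$, the distance $d(H_s\Phi(z),H_{\pi(s)}\Phi(z'))$ is as small as we wish for all $s\in E$, provided that $\eta$ is small. Take nearby lifts $x,y$ of $\Phi(z),\Phi(z')$. Then condition (a) holds with a unique map $\gamma$, which is locally constant and satisfies $\gamma(0)=1$. Theorem 2.3 shows that the set $E_1=\{\gamma=1\}\subset A_K$ satisfies

$$
|E_1\cap[0,r]|\geq\delta r/2\qquad\text{for all }r\le N. \tag{3.2}
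$$

By (3.1), there is $\rho_1=\rho_1(D_1)$ such that $\pi(\rho)\geq1$ for all $\rho\in E_1$ with $\rho\geq\rho_1$. For such $\rho$ we have $\sigma_i(\rho)>1/2>\sigma_i(0)$. By (2.1), the interval $[0,\rho]$ is therefore admissible.

*Step 2: proof of (i).* By (3.2), there is $\rho\in E_1$ with $\rho\le L$ and $|E_1\cap[0,\rho]|\geq\delta L/(8D_1)$. For large $L$, Lemma 2.4 shows that $[0,\rho]$ is a $(\kappa/2)$-block. This proves the second assertion.

On $[0,L^{1-\kappa}]$, it follows from (2.4), (2.2) and the block property that

$$
|a_i-a_i(0)|\le CL^{-\kappa\varphi_-},\qquad\big|\sigma_i-(\sigma_1-\sigma_1(0))\big|\le|\sigma_i(0)|+CL^{-\kappa/2}.
$$

By Lemma 2.2(i), $a_i(0)$ and $\sigma_i(0)$ are small when $\eta$ is small. Lemma 2.2(ii) now gives the required shadowing, with the map $\sigma_1-\sigma_1(0)$.

*Step 3: proof of (ii).* Here Step 1 applies for every $L$, with $\chi(s)=e^ts$ and the same lifts. So there are arbitrarily long admissible intervals $[0,\rho]$ with $\rho\in E_1$. By (2.4), $\nu_i([0,1])\le C_0\varepsilon_0\rho^{-\varphi_-}\to0$. Hence $x_i^-=y_i^-$, each $a_i$ is constant, and $y_i=h_{v_i}g_{a_i}x_i$ for some $v_i$. As $\rho\to\infty$ in $E_1$,

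$$
e^{a_i}=\lim\frac{\sigma_i(\rho)}{\rho}=\lim\frac{\pi(\rho)}{\rho}=\lim_{s\to\infty}\frac{\tau(z',e^ts)}{\tau(z,s)}=e^t .
$$

This completes the proof. ∎

### 3.2. The time change is a coboundary

In this subsection, $\Phi:Z\to Z'$ is a Kakutani equivalence and both products have at least two factors. So Proposition 3.2 applies to both $\Phi$ and $\Phi^{-1}$.

**Proposition 3.3.** *There are $t\in\mathbb R$, a measurable function $f$ and a measure isomorphism $\Psi:(Z,\mu,H)\to(Z',\mu',H)$ such that $\Phi(z)=H_{f(z)}G_t\Psi(z)$ for a.e. $z$.*

We first make two reductions, following [LW]. Composing $\Phi$ with some $G_t$, we may assume by (1.2) that $\int\alpha\,d\mu=1$.

Next, fix a small $t_0>0$ and write $G^n=G_{nt_0}$. We have $d(H_sz,H_{e^{t_0}s}G^1z)\le t_0$ for all $s$. So Proposition 3.2(ii) gives

$$
\Phi(G^1z)=h_{v(z)}G^1\Phi(z)
$$

on a set of positive measure. The vector $v(z)$ is unique, because the $\mathbb R^l$-action on $Z'$ is free. By (1.1) and (1.2), both the existence of $v(z)$ and its class modulo $\mathbb R\mathbf 1$ are invariant under $H$. By ergodicity, there is a constant $u$ such that $v(z)\in u+\mathbb R\mathbf 1$ for a.e. $z$. Composing $\Phi$ with $h_{u/(e^{t_0}-1)}$, we may assume that $u=0$.

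There are then measurable functions $f_n$ such that, almost everywhere,

$$
G^{-n}\Phi(G^nz)=H_{f_n(z)}\Phi(z),\qquad f_{n+j}(z)=f_n(z)+e^{-nt_0}f_j(G^nz). \tag{3.3}
$$

The key estimate is the following tail bound.

**Lemma 3.4.** *There are a set $Y\subset Z$ with $\mu(Y)>3/4$ and constants $\beta>0$ and $R_0,C_2<\infty$ such that, for all $j\geq1$ and $R\geq\max\{R_0,e^{jt_0/\beta}\}$,*

$$
\mu\big(z\in Y\cap G^{-j}Y:|f_j(z)|\geq R\big)\le C_2R^{-\beta}.
$$

We postpone its proof and first deduce the proposition.

*Proof of Proposition 3.3.* Shrink $Y$, keeping $\mu(Y)>1/2$, so that $\tau(z,s)/s\to1$ uniformly on $Y$ as $|s|\to\infty$. Let $\mathcal N(z)=\{n\geq1:G^nz\in Y\}$. For a.e. $z$ this set has density $\mu(Y)$, so its consecutive elements $n<n'$ satisfy $n'-n=o(n)$.

Apply Lemma 3.4 with $R=e^{nt_0/2}$ and $1\le j\le\beta n/2$. The resulting bounds are summable over $n$ and $j$. By the Borel–Cantelli lemma and (3.3), for a.e. $z$ and all large consecutive $n<n'$ in $\mathcal N(z)$,

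$$
|f_{n'}(z)-f_n(z)|\le e^{-nt_0/2}.
$$

Hence $f_n(z)$ converges along $\mathcal N(z)$ to a finite measurable limit $f_\infty(z)$.

Fix $s\in\mathbb R$. Computing $G^{-n}\Phi(G^nH_sz)$ in two ways gives

$$
f_n(H_sz)+\tau(z,s)-f_n(z)=e^{-nt_0}\tau(G^nz,e^{nt_0}s).
$$

For a.e. $z$ the set $\mathcal N(z)\cap\mathcal N(H_sz)$ is infinite, since $\mu(Y)>1/2$. Letting $n\to\infty$ along it, we obtain

$$
f_\infty(H_sz)+\tau(z,s)-s=f_\infty(z). \tag{3.4}
$$

By Fubini's theorem, the left-hand side is essentially constant in $s$ for all $z$ in an invariant set of full measure. Redefining $f_\infty(z)$ as this constant, we may assume that (3.4) holds on that set for all $s$.

Set $\Psi(z)=H_{f_\infty(z)}\Phi(z)$. By (3.4), $\Psi$ commutes with $H$. It maps the orbit of $z$ bijectively onto the orbit of $\Phi(z)$, so it is a bijection between invariant sets of full measure. The measure $\Psi_*\mu$ is $H$-invariant. Invariant sets have the same preimages under $\Psi$ and $\Phi$, so $\Psi_*\mu$ is carried by the $\mu'$-generic points. Therefore $\Psi_*\mu=\mu'$. Undoing the two reductions finishes the proof. ∎

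*Proof of Lemma 3.4.* Choose $Y$ with $\mu(Y)>3/4$ such that Proposition 3.2 applies to $\Phi$ on $Y$ and to $\Phi^{-1}$ on $\Phi(Y)$. We also require that (3.3) holds on $Y$ and that $\alpha$ is bounded below on $Y$. Let $\beta=\theta_0/6$, where $\theta_0$ is the constant of Lemma 2.5 for $Z'$. Set

$$
B=\{z\in Y\cap G^{-j}Y:R\le|f_j(z)|<2R\},\qquad B'=\Phi(G^jB).
$$

By (1.1), $\mu(B)\le C\mu'(B')$. Summing over dyadic values of $R$, it suffices to show that $\mu'(B')\le2R^{-\beta}$ for $R\geq\max\{R_0,e^{jt_0/\beta}\}$.

Let $g^{(1)}_\xi$ be the geodesic flow acting on the first factor of $Z'$ only. We claim that

$$
w\in B',\quad g^{(1)}_\xi w\in B',\quad|\xi|\le R^{\beta-1}\qquad\Longrightarrow\qquad|\xi|\le2/R. \tag{3.5}
$$

Given (3.5), for every $w\in Z'$ the set of $\xi\in[0,R^{\beta-1}]$ with $g_\xi^{(1)}w\in B'$ has diameter at most $2/R$. Since $g^{(1)}$ preserves $\mu'$, Fubini's theorem then gives $\mu'(B')\le2R^{-\beta}$.

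To prove (3.5), write $w=\Phi(G^jz)$ and $w':=g_\xi^{(1)}w=\Phi(G^jz')$ with $z,z'\in B$. We argue in four steps. The constants $\eta_3,\eta_2,\eta_1$ below are chosen in this order, and then $R_0$ is taken large. None of them depends on $j$.

1. We have $h_sg_\xi=g_\xi h_{e^{-\xi}s}$ and $|\xi|R^{1-2\beta}\le R^{-\beta}$. So $w'$ $(\eta_1,R^{1-2\beta})$-shadows $w$, with $\chi(s)=s$.
2. By Proposition 3.2(i) for $\Phi^{-1}$, with $\kappa=\beta$, the point $G^jz'$ $(\eta_2,R^{1-3\beta})$-shadows $G^jz$.
3. Since $e^{jt_0}\le R^\beta$, Lemma 3.1 shows that $z'$ $(\eta_3,R^{1-4\beta})$-shadows $z$.
4. By Proposition 3.2(i) for $\Phi$, with $\kappa=\beta$, there are lifts $x,y$ of $\Phi(z),\Phi(z')$ with $d(x,y)<\eta_0$, and a block $[0,\rho]$ of $(x,y)$ with $R^{1-5\beta}\le\rho\le R$. Moreover, $x$ lies in a fixed regular set.

The orbits of $\Phi(z)$ and $\Phi(z')$ have a second encounter. Let $r=f_j(z)$ and $r'=f_j(z')$. By (3.3),

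$$
H_r\Phi(z)=G^{-j}w,\qquad H_{r'}\Phi(z')=g_\xi^{(1)}G^{-j}w .
$$

Hence $\gamma H_{r'}y=g_\xi^{(1)}H_rx$ for some deck transformation $\gamma$. For the pair $(x,\gamma y)$ there are no poles, all $\nu_i$ vanish, and

$$
\sigma_1(s)=r'+e^{\xi}(s-r),\qquad\sigma_i(s)=r'+s-r\quad(i\geq2). \tag{3.6}
$$

As in the first step, $[r,r+R^{1-2\beta}]$ is admissible for this pair, and $r'$ is a partner of $r$. This interval is a block, since $|a_i-a_{i'}|\le|\xi|\le R^{\beta-1}$ for all $i,i'$.

Since $|r|,|r'|\le2R$, Lemma 2.5 with $L=2R$ shows that $\gamma=1$. So (3.6) describes the pair $(x,y)$ itself. As $0\in A(x,y)$, we conclude that

$$
|e^\xi-1|\,R\le|e^\xi-1|\,|r|=|\sigma_1(0)-\sigma_2(0)|\le1 .
$$

This proves (3.5), and with it the lemma. ∎

### 3.3. Proof of Theorem 1.2

Suppose first that $l=1$. Then $(Z,\mu,H)$ is standard by [Ra1, KVW2], so there is a Kakutani equivalence from a linear flow on $\mathbb T^2$ to it. Nearby points of $\mathbb T^2$ stay close for all time. By Proposition 3.2(ii), a set of positive measure is mapped into a single orbit $\{h_vz:v\in\mathbb R^k\}$. This is impossible, since such orbits are null sets. Hence $l\geq2$.

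By Proposition 3.3, it remains to identify an isomorphism $\Psi:(Z,\mu,H)\to(Z',\mu',H)$. For small $v\in\mathbb R^k$, the points $z$ and $h_vz$ stay close for all time. So Proposition 3.2(ii) gives $\Psi(h_vz)=h_{u(z)}\Psi(z)$ on a set of positive measure. Both this set and the function $u$ can be taken to be $H$-invariant. By ergodicity,

$$
\Psi\circ h_v=h_{Pv}\circ\Psi\qquad\text{a.e.}
$$

for some $Pv\in\mathbb R^l$.

The vectors $v$ with this property form a group, which is therefore all of $\mathbb R^k$. The map $P$ is additive. Its graph is closed, because both actions are continuous in measure. So $P$ is linear. Applying the same argument to $\Psi^{-1}$, we see that $P$ is invertible and $k=l$. Clearly $P\mathbf 1=\mathbf 1$.

Since horocycle flows are mixing, $h_v$ is ergodic exactly when all coordinates of $v$ are non-zero. Hence $P$ permutes the coordinate hyperplanes. Together with $P\mathbf 1=\mathbf 1$, this shows that $P$ is a permutation matrix. After reordering the factors, it is the identity.

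The sets invariant under all $h_v$ with $v_i=0$ are, up to null sets, those which depend only on the $i$-th coordinate. It follows that $\Psi=\psi_1\times\dots\times\psi_k$, where $\psi_i$ is an isomorphism between the horocycle flows of $S_i$ and $S_i'$. By Theorem 1.1, $\psi_i=h_{v_i}\circ d\iota_i$. Combining this with Proposition 3.3 and (1.2) proves the theorem. ∎

## 4. Examples

We conclude with three immediate consequences of Theorem 1.2.

**Example 4.1** (Perturbations of a hyperbolic metric)**.** Fix a closed oriented hyperbolic surface. All metrics which are $C^2$-close to the hyperbolic one have negative curvature, and their horocycle flows lie in a single Kakutani class. By Corollary 1.3, the squares of these flows are equivalent only when the metrics differ by a scaling and an orientation preserving diffeomorphism. Thus this infinite-dimensional moduli space of metrics injects into the set of Kakutani classes.

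**Example 4.2** (Time reversal)**.** Reversing the orientation of $S$ replaces $h_s$ by $h_{-s}$. Hence the three flows $h_s\times h_s$, $h_s\times h_{-s}$ and $h_{-s}\times h_{-s}$ are isomorphic if $S$ has an orientation reversing isometry. Otherwise, no two of them are Kakutani equivalent.

**Example 4.3** (Self-equivalences)**.** Suppose that $S$ has no non-trivial isometry. Then every Kakutani self-equivalence of $h\times h$ agrees, up to a displacement along orbits, with an element of the group generated by the maps $g_t\times g_t$, the maps $h_v\times\mathrm{id}$ and the exchange of the two factors.
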